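\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{asm}[thm]{Assumption}
\newtheorem{cons}[thm]{Construction}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ar}{\mathsf{ar}}
\newcommand{\tp}{\mathsf{tp}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EXP}{\textup{\textsc{ExpTime}}}

\begin{document}

\title[From Recursion on Trees to Deciding Unambiguity]
{From Recursion on Trees in Coalgebra\\ to Deciding Unambiguity}
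\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{trees, coalgebra, tree automata, unambiguity, decidability}

\begin{abstract}
A tree automaton is called \emph{unambiguous} if no tree has two accepting runs. Some regular languages of infinite trees have no unambiguous automaton, and it has been an open problem whether one can decide which languages do.

We show that this problem is decidable, and in fact \EXP-complete. A language is unambiguous iff it satisfies two closure conditions with respect to a relation on the types of any automaton recognizing it. In that case, connected components of the relation serve as the states of an unambiguous automaton. The result holds for the trees of every analytic functor with a finite signature, and so in particular for infinite binary trees.

Both directions of the characterization rest on a recursion principle for possibly infinite trees, which we prove along the way.
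\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\emph{Unambiguity} lies between determinism and nondeterminism: an unambiguous automaton may guess, but on each input at most one guess succeeds. Every regular language of finite words, infinite words or finite trees has an unambiguous automaton. For infinite trees this fails. For instance, no unambiguous automaton recognizes the binary trees in which some node is labelled~$a$~\cite{CLNW10}. This raises the \emph{unambiguity problem}: given a parity tree automaton, is there an equivalent unambiguous one? No decision procedure has been known (see~\cite{BS13}).

We solve this problem for trees in the sense of Wi{\ss}mann, Kocsis, Rot and Turkenburg~\cite{WKRT25}, who single out trees among pointed coalgebras by a universal property and construct tree unravellings for all analytic functors. This setting covers ranked trees as well as trees whose children are ordered only up to a symmetry.

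\begin{mainthm}
For parity automata on the trees of an analytic functor with a finite signature, the unambiguity problem is decidable in exponential time, and an equivalent unambiguous automaton can be computed whenever one exists. The problem is \EXP-hard already for infinite binary trees.
\end{mainthm}

Our starting point is a question at the end of~\cite{WKRT25}, which asks for a recursion principle that applies to infinite trees. The principle we use (Theorem~\ref{thm:recursion}) says that recursion into a finite algebra always has a solution, even if the algebra prescribes values along infinite paths as well as at nodes. Solutions need not be unique, and this is what governs ambiguity.

The \emph{type} of a tree is the set of states from which a given automaton accepts it. Labelling each node by the type of its subtree solves a recursion of the above kind. If another solution puts the type $h$ at the root, we say that the tree \emph{imitates}~$h$. We prove that a language is unambiguous iff it satisfies the two conditions in Table~\ref{tab:conditions} (Theorem~\ref{thm:char}).

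\begin{table}[ht]\centering\small
\begin{tabular}{@{}lp{.43\textwidth}p{.36\textwidth}@{}}
\toprule
Condition & Meaning & A language violating it\\
\midrule
(U1) & A tree that imitates the type of a member is a member.
     & Some node is labelled $a$.\\[2pt]
(U2) & Replacements of subtrees by imitated types that preserve membership one at a time also preserve it jointly.
     & The left or the right subtree of the root contains no $a$.\\
\bottomrule
\end{tabular}
\medskip
\caption{The two conditions that characterize unambiguity.}
\label{tab:conditions}
\end{table}

The key idea is to view imitation as a graph on the finite set of types. An unambiguous automaton has to partition the admissible tuples of types at the children of a node into products, one for each transition. Conditions (U1) and (U2) force the \emph{connected components} of this set of tuples to be products, and so they provide a canonical partition (Construction~\ref{cons:automaton}). In particular, there is no need to search through ever finer notions of type.

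\subsection*{Related Work}
The first language without an unambiguous automaton is due to Niwi\'nski and Walukiewicz (see~\cite{CLNW10}). Its ambiguity follows from the undefinability of choice on the binary tree~\cite{GS83}. Rabinovich and Tiferet~\cite{RT21} show that the degrees of ambiguity form a strict hierarchy, and Skrzypczak~\cite{Skr18} shows that unambiguous languages occur arbitrarily high in the index hierarchy.

The closest work is by Bilkowski and Skrzypczak~\cite{BS13}. They study \emph{bi-unambiguous} languages, that is, unambiguous languages with an unambiguous complement, and give a procedure that recognizes them provided that a conjecture about choice on thin trees holds. One form of the conjecture is that every tree has a \emph{consistent marking} in every finite thin algebra. Our solutions are their consistent markings, and Theorem~\ref{thm:recursion} contains this existence statement. It is listed as open by Blumensath~\cite{Blu26}; since we need it as a tool, we prove it in full. From~\cite{BS13} we also take the ideas of lifting a marking to a finer algebra and of reading a run off a marking. Their criterion is symmetric in a language and its complement, so it does not address unambiguity even when the conjecture is granted. For example, the deterministic language of trees without $a$ is not bi-unambiguous. The characterization by (U1) and (U2) and the automaton of components are the main contributions of the present paper.

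Chernev, C\^irstea, Hansen and Kupke~\cite{CCHK25a,CCHK25b} introduce coherent algebras for analytic functors. They show that markings exist uniquely on \emph{thin} coalgebras, which have countably many paths from each state, and use this for unambiguous acceptance of such coalgebras. Our Lemma~\ref{lem:order} borrows the method of minimal images from tame congruence theory~\cite{HM88}.

\subsection*{Structure of the paper}
Section~\ref{sec:prelims} fixes notation for trees and automata. Section~\ref{sec:recursion} proves the recursion principle, and Section~\ref{sec:imitation} applies it to the imitation relation. Section~\ref{sec:unamb} contains the characterization and the construction of unambiguous automata. Section~\ref{sec:complexity} determines the complexity, and Section~\ref{sec:fw} lists open questions.

\section{Preliminaries}\label{sec:prelims}

We assume familiarity with automata on infinite words and trees~\cite{Tho97}. Throughout, $\Sigma$ is a finite nonempty signature, each $\sigma\in\Sigma$ comes with a group $G_\sigma$ of permutations of its arguments, and $F$ is the analytic set functor
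\[
  FX=\coprod_{\sigma\in\Sigma}X^{\ar(\sigma)}/G_\sigma .
\]
We write $[\sigma;x_1,\dots,x_n]$ for the elements of $FX$.

\begin{defi}[{\cite{WKRT25}}]
A pointed $F$-coalgebra is a \emph{tree} if every morphism of pointed coalgebras into it has a section that is again such a morphism.
\end{defi}

A \emph{$\Sigma$-tree} $t$ is a prefix-closed set of words over the positive integers, with root $\eps$, together with labels $t(v)\in\Sigma$ such that the children of $v$ are $v1,\dots,vn$ for $n=\ar(t(v))$. It is a pointed $F$-coalgebra via $v\mapsto[t(v);v1,\dots,vn]$. As one expects from~\cite{WKRT25}, there are no other trees.

\begin{lem}
A pointed $F$-coalgebra is a tree iff it is isomorphic to a $\Sigma$-tree.
\end{lem}
\begin{proof}
Let $f$ be a pointed morphism into a $\Sigma$-tree $t$. We define a section $s$ by induction on depth, sending $\eps$ to the point. If $f(s(v))=v$, then the successor structure of $s(v)$ can be written as $[t(v);x_1,\dots,x_n]$ with $f(x_i)=vi$, and we put $s(vi)=x_i$.

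Conversely, let $C$ be a tree. Choose a representative of the successor structure of each state and unfold from the point. This gives a $\Sigma$-tree $t$ and a pointed morphism $t\to C$. The image of a section contains the root and is closed under children, so the section is an isomorphism.
\end{proof}

\begin{nota}
From now on, trees are presented as $\Sigma$-trees, and $t|_v$ is the subtree at $v$. A \emph{path} is an infinite sequence $v_0,v_1,\dots$ of nodes, each a child of the previous one. It is a \emph{branch} if $v_0=\eps$. Its \emph{side nodes} are the children of the $v_k$ that are not on the path. An \emph{antichain} is a set of nodes none of which is a proper prefix of another.
\end{nota}

\begin{defi}
An \emph{automaton} $\A=(Q,Q_0,\Delta,\Omega)$ has a finite set $Q$ of states, initial states $Q_0\subseteq Q$, transitions $\Delta\subseteq Q\times FQ$ and priorities $\Omega\colon Q\to\N$. We regard $\Delta$ as a set of tuples $(q,\sigma,q_1,\dots,q_n)$ that is closed under the groups $G_\sigma$.

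A \emph{run from $q$} on $t$ is a map $\rho$ from nodes to states with $\rho(\eps)=q$ and
\[ (\rho(v),t(v),\rho(v1),\dots,\rho(vn))\in\Delta \quad\text{for all } v. \]
It is \emph{accepting} if on every branch the largest priority seen infinitely often is even. If such a run exists, then $q$ \emph{accepts} $t$. The language $L(\A)$ consists of the trees accepted by an initial state.

The automaton is \emph{unambiguous} if every tree has at most one accepting run that starts in $Q_0$, and \emph{finitely ambiguous} if every tree has finitely many. A language has one of these properties if some automaton recognizing it does.
\end{defi}

If all symbols are binary and all groups are trivial, these are the classical notions for infinite binary trees.

\section{Recursion on Trees}\label{sec:recursion}

Recursion on a well-founded tree needs one operation for each symbol. On an infinite tree, we add an operation that evaluates paths.

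\begin{defi}[{cf.~\cite{CCHK25a}}]
Let $H$ be a finite nonempty set with operations $\sigma_H\colon H^{\ar(\sigma)}\to H$ for $\sigma\in\Sigma$. A \emph{step} $c$ consists of a symbol $\sigma$, a direction $1\le i\le\ar(\sigma)$, and \emph{side entries} $h_j\in H$ for $j\neq i$. It acts on $H$ by
\[ c(h)=\sigma_H(h_1,\dots,h_{i-1},h,h_{i+1},\dots,h_n). \]
Let $\St$ be the finite set of steps. We call $H$ a \emph{coherent algebra} if it is equipped with a Borel map $\pi\colon\St^\omega\to H$ such that
\[ \pi(c_0c_1c_2\cdots)=c_0(\pi(c_1c_2\cdots)). \]
\end{defi}

A path $\beta$ in a tree and an $H$-labelling $\lambda$ of its side nodes determine a sequence of steps, which we denote by $\lambda[\beta]$.

\begin{defi}
Let $H$ be a coherent algebra and $t$ a tree.
\begin{enumerate}
\item A \emph{solution} on $t$ is an $H$-labelling $\lambda$ of the nodes such that
\begin{align}
  \lambda(v)&=t(v)_H(\lambda(v1),\dots,\lambda(vn)) &&\text{for every node } v,\tag{E1}\\
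  \lambda(v_0)&=\pi(\lambda[\beta]) &&\text{for every path } \beta=(v_0,v_1,\dots).\tag{E2}
\end{align}
\item A family $S$ of nonempty sets $S_v\subseteq H$, one for each node, is \emph{closed} if for every labelling $\lambda$ with $\lambda(w)\in S_w$ for all $w$, the right-hand sides of (E1) and (E2) lie in $S_v$ and $S_{v_0}$, respectively.
\end{enumerate}
\end{defi}

\begin{rem}\label{rem:propagate}
If (E1) holds at $v_0,\dots,v_{k-1}$ and (E2) holds for $(v_k,v_{k+1},\dots)$, then (E2) holds for $(v_0,v_1,\dots)$, by coherence.
\end{rem}

\begin{exa}\label{exa:types}
For an automaton $\A$, the \emph{type} $\tp(t)$ is the set of states that accept~$t$. Let $H_\A$ be the set of all types of trees, and put
\[
 \sigma_H(h_1,\dots,h_n)=\{q\mid (q,\sigma,q_1,\dots,q_n)\in\Delta\text{ for some }q_1\in h_1,\dots,q_n\in h_n\}.
\]
A \emph{trace} on $c_0c_1\cdots$ is a sequence of states $p_0,p_1,\dots$ such that, for each $k$, some transition from $p_k$ for the symbol of $c_k$ has $p_{k+1}$ in the direction of $c_k$ and members of the side entries of $c_k$ elsewhere. Let $\pi(c_0c_1\cdots)$ be the set of first states of the traces that satisfy the parity condition.

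Cutting and pasting runs shows that $v\mapsto\tp(t|_v)$ satisfies (E1) and (E2) on every tree. Every tuple of types and every sequence of steps occurs in some tree, so the operations take values in $H_\A$. The fibres of $\pi$ are $\omega$-regular and hence Borel. Thus $H_\A$ is a coherent algebra.
\end{exa}

\begin{exa}
Take one binary symbol, $H=\{0,1\}$ and $\sigma_H(x,y)=x$. Coherence determines $\pi$ on sequences that turn right somewhere. On the others, let $\pi$ be $1$ minus the limit superior of the side entries. On the binary tree, the parity of the number of right turns is a solution, but no constant labelling is. So a solution may have to distinguish behaviourally equivalent nodes, and it matters that we work on the tree unravelling of a coalgebra.
\end{exa}

\begin{thm}[Recursion principle]\label{thm:recursion}
Let $H$ be a coherent algebra and $S$ a closed family on a tree $t$. Then there is a solution $\lambda$ on $t$ with $\lambda(v)\in S_v$ for all $v$.
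\end{thm}

The rest of this section proves the theorem.

\subsection{Invariant Preorders}
A relation on $X$ is \emph{invariant} under a set $M$ of maps $X\to X$ if every member of $M$ preserves it.

\begin{lem}\label{lem:order}
Let $M$ be a semigroup of maps on a finite set $X$, each of which has a fixed point. Let $e\in M$ be idempotent with $|eX|\ge2$, and let $h\in eX$. Then there are an invariant preorder $\sqsubseteq$ on $X$ and some $y\in eX$ with $h\sqsubseteq y$ and $y\not\sqsubseteq h$.
\end{lem}
\begin{proof}
Let $\theta$ be the least invariant equivalence that identifies all points of $eX$, and let $\eta$ be a maximal invariant equivalence strictly contained in $\theta$. The hypotheses pass to $X/\eta$, where $e$ is still nonconstant, and the conclusion pulls back to $X$. So we may assume that $\eta$ is equality. Call two distinct $\theta$-equivalent points a \emph{$\theta$-pair}, and put $M^1=M\cup\{\id\}$. Every $\theta$-pair $x,x'$ now generates $\theta$, that is:
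\begin{itemize}
\item[($*$)] any two $\theta$-equivalent points are joined by a chain of links $\{mx,mx'\}$ with $m\in M^1$.
\end{itemize}
It follows that:
\begin{itemize}
\item[($**$)] if a map $f$ separates some $\theta$-pair, then for every $\theta$-pair $x,x'$ there is $m\in M^1$ with $fmx\neq fmx'$.
\end{itemize}

Let $E$ be the set of those $f\in M$ that separate some $\theta$-pair and satisfy $fX\subseteq eX$. It contains $e$. Choose $f\in E$ whose image $U$ has the least size. The image of a $\theta$-pair separated by $f$ is again a $\theta$-pair, so by ($**$) we have $fmf\in E$ for some $m\in M^1$. By minimality, $fm$ permutes $U$. Hence some power $p\in M$ of $fm$ has image $U$ and is the identity on $U$.

For every $m\in M^1$, the restriction of $pm$ to $U$ is constant or a permutation, because $pmp\in E$ if it is not constant. These permutations form a group $\Gamma$. Each of them has a fixed point, since $pm\in M$ has one and it lies in $U$. Applying $p$ to the chains in ($*$) shows that, for distinct $x,x'\in U$, the graph on $U$ with edges $\{\gamma x,\gamma x'\}$, $\gamma\in\Gamma$, is connected.

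Suppose that $\Gamma$ is nontrivial. Taking $x,x'$ in one orbit, we see that $\Gamma$ is transitive. By the orbit counting lemma, its members have one fixed point on average. The identity has at least two, so some member has none, a contradiction. Hence $\Gamma$ is trivial, the graph has a single edge, and we may write $U=\{0,1\}$.

Define $x\sqsubseteq x'$ iff $pmx\le pmx'$ for all $m\in M^1$. This is an invariant preorder. It is antisymmetric on $eX$ by ($**$), and $0\sqsubseteq1$ because $\Gamma$ is trivial. By ($*$), a chain of links $\{m0,m1\}$ joins $h$ to another point of $eX$. Applying $e$ gives a chain inside $eX$ with the same ends, in which consecutive points are comparable. So $h$ is strictly comparable with some $y\in eX$. Reversing the preorder if necessary completes the proof.
\end{proof}

\subsection{Construction}
Since $H$ is finite, the pointwise intersection of a chain of closed families is a closed family. By Zorn's lemma, it suffices to prove Theorem~\ref{thm:recursion} in the following case.

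\begin{asm}
For the rest of this section, $S$ is a closed family on $t$ that is minimal under pointwise inclusion.
\end{asm}

Suppose that a \emph{target} $a_w\in S_w$ is given for every node $w$. A \emph{piece at $v$} consists of the following data:
\begin{itemize}
\item a set $D$ of nodes in the subtree at $v$ that contains $v$ and the parent of each of its other members; its \emph{frontier} is the set of children of nodes in $D$ that are not in $D$;
\item labels $\lambda(w)\in S_w$ on $D$ and its frontier, such that $\lambda(w)=a_w$ on the frontier, (E1) holds on $D$, and (E2) holds for all paths inside $D$.
\end{itemize}
The \emph{value} of the piece is $\lambda(v)$.

\begin{lem}\label{lem:pieces}
For every choice of targets, every $h\in S_v$ is the value of a piece at $v$.
\end{lem}
\begin{proof}
Let $S'_v\subseteq S_v$ be the set of values of pieces at $v$. It is nonempty, as we can take $D=\{v\}$. By minimality, it suffices to show that $S'$ is closed.

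Given pieces at all children of $v$, add $v$ to their union and label it according to (E1). Given pieces at all side nodes of a path, add the path to their union and label its nodes according to (E2); then (E1) holds along the path by coherence. In both cases the new labels lie in $S$, because $S$ is closed. A path in the new set either stays among the added nodes or eventually stays in one of the given pieces. So (E2) holds by Remark~\ref{rem:propagate}, and we have obtained a piece.
\end{proof}

For a node $u$ and a proper descendant $w$, let $M(u,w)$ be the set of maps $S_w\to S_u$ obtained by composing the steps on the way from $u$ to $w$, with side entries chosen from $S$ in all possible ways.

\begin{cons}\label{cons:solution}
A \emph{request} is a pair $(d,\sqsubseteq)$ of a number $d\in\N$ and a preorder on $H$. Fix a sequence of requests in which each request occurs infinitely often, and let $(d,\sqsubseteq)$ be its $k$-th member. For a node $w$ of depth greater than $d$, with ancestor $u$ at depth $d$, define a preorder on $S_w$ by
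\[ x\sqsubseteq_w y \quad\text{iff}\quad m(x)\sqsubseteq m(y)\text{ for all }m\in M(u,w). \]
Let $a^k_w\in S_w$ be maximal, in the sense that $a^k_w\sqsubseteq_w y$ implies $y\sqsubseteq_w a^k_w$. For the other nodes, let $a^k_w\in S_w$ be arbitrary.

We build a labelling $\lambda$ in rounds $k=0,1,\dots$. At the start, the root is the only frontier node and has any label in $S_\eps$. In round $k$, we use Lemma~\ref{lem:pieces} to attach to each frontier node $v$ a piece with value $\lambda(v)$ and targets $a^k_w$. The frontier after round $k$ has depth greater than $k$, so every node ends up in a piece.
\end{cons}

\begin{proof}[Proof of Theorem~\ref{thm:recursion}]
The labelling $\lambda$ from Construction~\ref{cons:solution} lies in $S$ and satisfies (E1). By Remark~\ref{rem:propagate}, it remains to check (E2) for infinitely many suffixes of each branch $\beta$. This is clear if $\beta$ eventually stays in one piece. So assume that $\beta$ meets the frontier of every round.

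For $u$ on $\beta$, let $\lambda'(u)\in S_u$ be the right-hand side of (E2) for the suffix starting at $u$. For $w$ below $u$ on $\beta$, let $e(u,w)\in M(u,w)$ be the composite whose side entries are given by $\lambda$. It maps $\lambda(w)$ to $\lambda(u)$ and $\lambda'(w)$ to $\lambda'(u)$. By Ramsey's theorem, there are nodes $u_0,u_1,\dots$ of increasing depth on $\beta$ such that
\[
 X=S_{u_i},\quad h=\lambda(u_i),\quad h'=\lambda'(u_i),\quad M=M(u_i,u_j),\quad e=e(u_i,u_j)
\]
do not depend on $i<j$. Then $M$ is a semigroup of maps on $X$, the map $e\in M$ is idempotent, and $h,h'\in eX$. We have to show that $h=h'$.

\smallskip
\emph{Claim 1: every $m\in M$ has a fixed point.}
Let $p$ be an idempotent power of $m$, so that $m$ permutes $Y=pX$. For each $i$, choose two sequences of steps from $u_i$ to $u_{i+1}$, with side entries in $S$, whose composites are $p$ and $mp$. For $z\in\{0,1\}^\omega$, concatenate these blocks, using the first choice if $z_i=0$ and the second if $z_i=1$. Let $f_i(z)$ be the value of $\pi$ on the part starting at $u_i$. It lies in $X$ because $S$ is closed, and then in $Y$ by coherence. Hence
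\[ f_0(z)=m^{z_0+\dots+z_{i-1}}(f_i(z)), \]
and changing one bit of $z$ from $0$ to $1$ changes $f_0(z)$ to $m(f_0(z))$.

The map $f_0$ is Borel with finite range, so some fibre $f_0^{-1}(y)$ is comeagre in a cylinder of $\{0,1\}^\omega$~\cite[\S8]{Kec95}. Flipping a bit that the cylinder leaves free is a homeomorphism of the cylinder. So the fibre contains two points that differ exactly in that bit, and $m(y)=y$.

\smallskip
\emph{Claim 2: if $\sqsubseteq$ is an $M$-invariant preorder on $X$ and $h\sqsubseteq y$, then $e(y)\sqsubseteq h$.}
Extend $\sqsubseteq$ reflexively to $H$, and let $d$ be the depth of $u_0$. Take a round $k\ge d$ with request $(d,\sqsubseteq)$. Let $w$ be the node of $\beta$ on the frontier after that round, and choose $u_j$ below $w$. Put $b=e(u_0,w)$ and $c=e(w,u_j)$, so that $bc=e$ and $c(h)=a^k_w$. For each $m\in M(u_0,w)$, the map $mc$ lies in $M$ and preserves $\sqsubseteq$. Therefore $c(h)\sqsubseteq_w c(y)$. Maximality gives $c(y)\sqsubseteq_w c(h)$, and applying $b$ gives $e(y)\sqsubseteq e(h)=h$.

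\smallskip
If $|eX|\ge 2$, then Claim 1 and Lemma~\ref{lem:order} contradict Claim 2. So $h=h'$.
\end{proof}

\section{Imitation}\label{sec:imitation}

From now on, we fix an automaton $\A$ and write $H=H_\A$ for its algebra of types (Example~\ref{exa:types}).

\begin{nota}
For an antichain $W$ in $t$ and a map $g\colon W\to H$, we write $t[g]$ for a tree obtained by replacing each $t|_w$ by some tree of type $g(w)$. For a single node we write $t[w\mapsto h]$. By cutting and pasting runs, the types at the nodes outside the replaced subtrees do not depend on which trees are chosen.
\end{nota}

\begin{defi}
A tree \emph{imitates} $h'\in H$ if it has a solution with root label $h'$. We write $h\preceq h'$ if some tree of type $h$ imitates $h'$.
\end{defi}

The relation $\preceq$ is reflexive. We neither claim nor use that it is transitive.

\begin{exa}\label{exa:imitate}
Let $\Sigma$ consist of binary symbols, among them $a$ and $b$, and let $t_b$ be the tree labelled $b$ everywhere. At every node of $t_b$, take the set of types of the trees that contain an $a$. This family is closed. By Theorem~\ref{thm:recursion}, there is a tree $s$ containing an $a$ with $\tp(t_b)\preceq\tp(s)$, whatever the automaton $\A$ is.
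\end{exa}

\begin{lem}\label{lem:monotone}
If $\tp(t|_w)\preceq g(w)$ for all $w$ in an antichain $W$, then $\tp(t)\preceq\tp(t[g])$. In particular, each $\sigma_H$ preserves $\preceq$ in each argument, and $\pi$ preserves $\preceq$ in all side entries simultaneously.
\end{lem}
\begin{proof}
Without changing $\tp(t)$, we may assume that each $t|_w$ has a solution with root label $g(w)$. Label these subtrees by their solutions, and the other nodes by their types in $t[g]$. Then (E1) holds everywhere. A path that enters none of these subtrees satisfies (E2) because it does so in $t[g]$. The other paths satisfy it by Remark~\ref{rem:propagate}.
\end{proof}

Call a state of an automaton \emph{useful} if it occurs in some accepting run from an initial state. For a finitely ambiguous automaton, a solution cannot falsely claim that a useful state accepts.

\begin{lem}\label{lem:true}
Let $\B$ be finitely ambiguous, and let $\mu$ be a solution on $t$ in $H_\B$. Then every useful state $q\in\mu(\eps)$ accepts $t$.
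\end{lem}
\begin{proof}
Using (E1), construct top-down a run $\rho$ from $q$ with $\rho(v)\in\mu(v)$ for all $v$. Let $\beta=(v_0,v_1,\dots)$ be a branch, and obtain $t'$ from $t$ by putting a tree of $\B$-type $\mu(w)$ at each side node $w$ of $\beta$. By (E2), $t'|_{v_k}$ has $\B$-type $\mu(v_k)$. So for every $k$, some accepting run from $q$ on $t'$ agrees with $\rho$ on $v_0,\dots,v_k$.

There are only finitely many accepting runs from $q$ on $t'$, since they can all be grafted into one run witnessing that $q$ is useful. One of them therefore agrees with $\rho$ on all of $\beta$, and $\rho$ satisfies the parity condition on $\beta$.
\end{proof}

The recursion principle transfers this fact to the types of $\A$, although $\A$ need not be related to $\B$ in any way.

\begin{prop}\label{prop:lift}
Let $\B$ be finitely ambiguous and let $h\preceq h'$ in $H$. There are trees $s$ and $s'$ of $\A$-types $h$ and $h'$ such that every useful state of $\B$ that accepts $s'$ also accepts $s$.
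\end{prop}
\begin{proof}
Let $s$ be a tree of type $h$ with a solution $\lambda$ such that $\lambda(\eps)=h'$. The types of the disjoint union $\A+\B$ are pairs of an $\A$-type and a $\B$-type, and its operations work componentwise. Put
\[ S_v=\{(x,y)\in H_{\A+\B}\mid x=\lambda(v)\}. \]
These sets are nonempty because each $\lambda(v)$ is the type of a tree, and they form a closed family because $\lambda$ is a solution. Theorem~\ref{thm:recursion} yields a solution $(\lambda,\mu)$ on $s$. Let $s'$ be a tree of type $(\lambda(\eps),\mu(\eps))$, and apply Lemma~\ref{lem:true} to $\mu$.
\end{proof}

\section{Unambiguity}\label{sec:unamb}

\subsection{Characterization}
Fix a set $P\subseteq H$ and let $L=\{t\mid\tp(t)\in P\}$. Both $L(\A)$ and its complement are of this form.

\begin{thm}\label{thm:char}
The language $L$ is unambiguous iff the following two conditions hold.
\begin{enumerate}
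\item[\textup{(U1)}] If $h\preceq h'$ and $h'\in P$, then $h\in P$.
\item[\textup{(U2)}] Let $t\in L$, let $W$ be an antichain in $t$, and let $g\colon W\to H$. If $\tp(t|_w)\preceq g(w)$ and $t[w\mapsto g(w)]\in L$ for every $w\in W$, then $t[g]\in L$.
\end{enumerate}
Moreover, \textup{(U1)} holds whenever $L$ is finitely ambiguous.
\end{thm}

\begin{exa}\label{exa:ambiguous}
Take $t_b$ and $s$ from Example~\ref{exa:imitate}. The language of trees containing an $a$ violates (U1), since it contains $s$ but not $t_b$. The language of trees $t$ such that $t|_1$ or $t|_2$ contains no $a$ violates (U2): in $t_b$ we can put $s$ at either child of the root, but not at both. Languages of these two kinds are known to be ambiguous~\cite{CLNW10,RT21}. By the theorem, failures of (U1) and (U2) are the only obstructions.
\end{exa}

\begin{proof}[Proof of necessity in Theorem~\ref{thm:char}]
Let $\B$ be a finitely ambiguous automaton for $L$. Given $h\preceq h'\in P$, take $s,s'$ from Proposition~\ref{prop:lift}. Some initial state of $\B$ accepts $s'$. It is useful, so it accepts $s$, and $h\in P$. This is (U1).

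Now let $\B$ be unambiguous, and let $t,W,g$ be as in (U2). For each $w\in W$, take trees $s_w,s'_w$ from Proposition~\ref{prop:lift} for $\tp(t|_w)\preceq g(w)$. The hypotheses and the conclusion depend on $t|_w$ only through its type, so we may assume that $t|_w=s_w$. Let $\rho$ be the unique accepting run of $\B$ on $t$ from an initial state.

Fix $w\in W$. The tree obtained by replacing only $t|_w$ by $s'_w$ lies in $L$, so it has an accepting run from an initial state. Let $q$ be its state at $w$. Then $q$ is useful and accepts $s'_w$, so it also accepts $s_w$. Exchanging the part of the run below $w$ gives an accepting run on $t$, which must be $\rho$. Hence $\rho(w)=q$, and so $\rho(w)$ accepts $s'_w$.

This holds for all $w\in W$. Grafting the corresponding runs on the trees $s'_w$ into $\rho$ gives an accepting run on $t[g]$.
\end{proof}

\subsection{Construction}
We turn to sufficiency.

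\begin{asm}
Until the proof of Theorem~\ref{thm:char} is complete, $L$ satisfies (U1) and (U2).
\end{asm}

Write $h\sim h'$ if $h\preceq h'$ or $h'\preceq h$. This makes $H$ a graph. Two tuples in $H^n$ are adjacent if they differ in at most one coordinate and are related by $\sim$ there. The \emph{components} of a subset are the connected components of the induced subgraph. A subset of $H^n$ is \emph{lower} if it is closed under replacing a coordinate $h'$ by any $h\preceq h'$. Components of lower sets are lower. By (U1), $P$ is lower.

\begin{cons}\label{cons:automaton}
The \emph{automaton of components} has the nonempty subsets of $H$ as states. Its initial states are the components of $P$, and
\[
 (K,\sigma,K_1,\dots,K_n)\text{ is a transition iff }K_1\times\dots\times K_n\text{ is a component of }\sigma_H^{-1}(K).
\]
For $n=0$, this means that the constant $\sigma_H$ lies in $K$. A run is \emph{good} if it starts in an initial state and is a closed family.
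\end{cons}

We show that the trees in $L$ have exactly one good run and the other trees have none. Afterwards, we express goodness by a parity condition.

\begin{lem}\label{lem:sound}
A tree has at most one good run, and if it has one, then it lies in $L$.
\end{lem}
\begin{proof}
Let $\rho$ be a good run on $t$. If $K$ is lower, then $\sigma_H^{-1}(K)$ is lower by Lemma~\ref{lem:monotone}, and so are the factors of any of its components that is a product. By induction on depth, all sets $\rho(v)$ are lower.

By Theorem~\ref{thm:recursion}, there is a solution $\lambda$ with $\lambda(v)\in\rho(v)$ for all $v$. Its restriction to $t|_v$ shows that $\tp(t|_v)\preceq\lambda(v)$, and hence $\tp(t|_v)\in\rho(v)$. In particular, $\tp(t)\in P$, and $\rho(\eps)$ is the component of $P$ containing $\tp(t)$. Likewise, $\rho(v1)\times\dots\times\rho(vn)$ is the component of $t(v)_H^{-1}(\rho(v))$ containing the tuple of types at the children of $v$. This determines $\rho$.
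\end{proof}

For the existence of good runs, we need the relevant components to be products. We write $x[i\mapsto y]$ for the tuple $x$ with its $i$-th coordinate replaced by $y$.

\begin{lem}\label{lem:box}
Let $B\subseteq H^n$ have the following property: if $x$, $x[i\mapsto y]$ and $x[j\mapsto z]$ lie in $B$, where $i\neq j$, $y\sim x_i$ and $z\sim x_j$, then $x[i\mapsto y][j\mapsto z]\in B$. Then the component of each $x\in B$ is $\prod_i K_i(x)$, where $K_i(x)$ is the component of $x_i$ in $\{y\mid x[i\mapsto y]\in B\}$.
\end{lem}
\begin{proof}
Let $x'=x[j\mapsto z]\in B$ be adjacent to $x$. Clearly $K_j(x')=K_j(x)$. For $i\ne j$, take a walk $x_i=y_0,y_1,\dots,y_r$ in $K_i(x)$. Applying the hypothesis successively at the tuples $x[i\mapsto y_k]$ shows that all $x'[i\mapsto y_k]$ lie in $B$. So $K_i(x)\subseteq K_i(x')$, and equality follows by symmetry.

The sets $K_i$ are thus constant on the component of $x$, which is therefore contained in their product. Conversely, every point of the product is reached by moving the coordinates one after another.
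\end{proof}

\begin{lem}\label{lem:complete}
Every $t\in L$ has a good run.
\end{lem}
\begin{proof}
For each node $v$, put
\[ U_v=\{h\in H\mid t[v\mapsto h]\in L\}, \]
and let $K_v$ be the component of $\tp(t|_v)$ in $U_v$. The sets $U_v$ are lower, by Lemma~\ref{lem:monotone} and (U1). We show that $v\mapsto K_v$ is a good run. It starts in an initial state because $U_\eps=P$.

\smallskip
\emph{Transitions.} Let $\sigma=t(v)$. The set $B=\sigma_H^{-1}(U_v)$ is lower, and we check the hypothesis of Lemma~\ref{lem:box} for it. If $y\preceq x_i$ or $z\preceq x_j$, the conclusion holds because $B$ is lower. Otherwise $x_i\preceq y$ and $x_j\preceq z$. Then it follows from (U2) with $W=\{vi,vj\}$, applied to the tree obtained from $t$ by putting trees of types $x_1,\dots,x_n$ at the children of $v$.

By Lemma~\ref{lem:box}, the component of $(\tp(t|_{v1}),\dots,\tp(t|_{vn}))$ in $B$ is $C=\prod_iK_{vi}$. By Lemma~\ref{lem:monotone}, its image under $\sigma_H$ is a connected subset of $U_v$. The image contains $\tp(t|_v)$, so $C\subseteq\sigma_H^{-1}(K_v)\subseteq B$. Thus $C$ is a component of $\sigma_H^{-1}(K_v)$, as required. In particular,
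\begin{equation}\label{eq:box}
  \sigma_H(K_{v1}\times\dots\times K_{vn})\subseteq K_v .
\end{equation}

\smallskip
\emph{Paths.} Fix a path $(v_0,v_1,\dots)$, and let $W_k$ be the set of side nodes of its suffix $\beta_k=(v_k,v_{k+1},\dots)$. For $g\in\prod_{w\in W_0}K_w$, put $\pi_k(g)=\pi(g[\beta_k])$. Call $g$ \emph{safe} if $\pi_k(g)\in K_{v_k}$ for all $k$. The map $w\mapsto\tp(t|_w)$ is safe, and we have to show that every $g$ is safe.

Each $K_w$ is connected and has at most $|H|$ elements, and $\preceq$ is reflexive. So every $g$ is reached from $w\mapsto\tp(t|_w)$ by at most $2|H|$ moves within the product, each of which goes up along $\preceq$ in all coordinates or down in all coordinates. It therefore suffices to consider one such move from a safe $g$ to some $g'$. By Lemma~\ref{lem:monotone}, $\pi_k(g)\sim\pi_k(g')$, so we only need to show that $\pi_k(g')\in U_{v_k}$.

For a move down, this holds because $U_{v_k}$ is lower. For a move up, let $t'=t[g|_{W_k}]$. Its subtree at $v_j$ has type $\pi_j(g)\in K_{v_j}$ for all $j\ge k$; in particular $t'\in L$. Let $w\in W_k$ be a child of $v_j$, and consider $t'[w\mapsto g'(w)]$. In this tree, the type at every child $u$ of $v_j$ lies in $K_u$. Applying~\eqref{eq:box} at $v_j,v_{j-1},\dots,v_k$ shows that the type at $v_k$ lies in $K_{v_k}$, so $t'[w\mapsto g'(w)]\in L$. Now (U2) gives $t'[g'|_{W_k}]\in L$, that is, $\pi_k(g')\in U_{v_k}$.
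\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:char}]
Every run of the automaton of components is closed under the operations $\sigma_H$. Closure under $\pi$ is a condition on each branch separately. Reading a branch as a sequence of pairs of a transition and a direction, it says: for every suffix and every choice of side entries from the states at the side nodes, the value of $\pi$ lies in the first state of the suffix. The fibres of $\pi$ are $\omega$-regular, so this condition is $\omega$-regular, and a deterministic parity word automaton $\mathcal D$ recognizes it.

Since $\Delta$ is closed under the groups $G_\sigma$, so are the transitions of the automaton of components. For the same reason, the condition is unaffected by permuting any of the transitions together with their directions. We may therefore let $\mathcal D$ read orbits of such pairs. Running $\mathcal D$ along all branches in a second component of the state, and taking its priorities, gives an automaton for the functor $F$. As $\mathcal D$ is deterministic, its accepting runs from initial states correspond bijectively to good runs. By Lemmas~\ref{lem:sound} and~\ref{lem:complete}, it is unambiguous and recognizes~$L$.
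\end{proof}

The degrees of ambiguity form a strict hierarchy~\cite{RT21}. Its finite part collapses once the complement is constrained as well.

\begin{cor}
If a language and its complement are both finitely ambiguous, then both are unambiguous.
\end{cor}
\begin{proof}
Let $\A$ recognize the language. By (U1) for $P$ and for $H\setminus P$, both sets are closed under $\preceq$ in both directions. So both satisfy (U2), by Lemma~\ref{lem:monotone}.
\end{proof}

\section{Complexity}\label{sec:complexity}

The relation $\preceq$ and the conditions (U1) and (U2) are expressible in monadic second-order logic on trees, so decidability already follows from Rabin's theorem. We now determine the complexity. The input consists of $\Sigma$, with arities in unary, and of $\A$, with $\Delta$ listed as a set of tuples. The conditions do not mention the groups $G_\sigma$, so we may ignore the groups here.

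Call an automaton \emph{small} if it has exponentially many states and polynomially many priorities, measured in the size of the input. We use three standard facts, over alphabets of at most exponential size.
\begin{enumerate}
\item An alternating parity tree automaton with polynomially many states, whose transition formulas are computable in exponential time, can be turned into a small nondeterministic one in exponential time~\cite{MS95}.
\item A nondeterministic parity word automaton with polynomially many states can be turned into a small deterministic one in exponential time~\cite{Pit07}.
\item A game on an arena of size $N$ with a Streett condition of $k$ pairs can be solved in time $(Nk)^{O(k)}$~\cite{EJ99}. In particular, emptiness of small tree automata is decidable in exponential time.
\end{enumerate}

We apply (1) to trees annotated with polynomially many subsets of $Q$ per node. With polynomially many states, an alternating automaton can test the annotation of a child bit by bit. It can therefore check any constraint between a node and its children that is computable in exponential time. It can also check that an annotation gives the type of a subtree, by starting $\A$ in the listed states and the dual of $\A$ in the others. Thus $H$ is computed by $2^{|Q|}$ emptiness tests.

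\begin{lem}\label{lem:compute}
The relation $\preceq$ is computable in exponential time.
\end{lem}
\begin{proof}
Fix $h,h'\in H$. We look for a tree $t$ of type $h$ and an $H$-labelling $\lambda$ with $\lambda(\eps)=h'$ and (E1) such that, for every path $\beta=(v_0,v_1,\dots)$,
\[
 \text{(a)}\quad\pi(\lambda[\beta])\subseteq\lambda(v_0)
 \qquad\text{and}\qquad
 \text{(b)}\quad\lambda(v_0)\subseteq\pi(\lambda[\beta]).
\]
Let the letter at a node record its symbol, its label and the labels of its children. Condition (a) says that every trace starting outside $\lambda$ violates the parity condition, which universal branching can check with polynomially many states. So there is a small nondeterministic automaton $\mathcal N$ for all requirements except (b). For each nonempty $Z\subseteq Q$, let $\mathcal D_Z$ be a small deterministic automaton for the sequences of steps $c_0c_1\cdots$ with $\pi(c_0c_1\cdots)\cap Z\neq\emptyset$.

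\smallskip
\emph{A game.} A position holds a state of $\mathcal N$, the current label (initially $h'$), and $2|Q|$ tokens, each of which is idle or in a state of some $\mathcal D_Z$. Initially all tokens are idle. A round proceeds as follows.
\begin{itemize}
\item Refuter may restart any tokens, each in the initial state of some $\mathcal D_Z$ with $Z$ a nonempty subset of the current label.
\item Prover picks a letter carrying the current label and a matching transition of $\mathcal N$.
\item Refuter picks a child, and the tokens that are not idle read the resulting step.
\end{itemize}
A player who cannot move loses. Prover wins an infinite play if the parity condition of $\mathcal N$ holds and every token that has a last restart accepts from then on. This is a conjunction of $2|Q|+1$ parity conditions, hence a Streett condition with polynomially many pairs, on an arena of exponential size. So the game can be solved in exponential time.

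If $t$ and $\lambda$ exist, Prover wins by following them and an accepting run of $\mathcal N$. For the converse, we give a rule for restarting tokens that depends only on the play so far and makes Prover lose on every branch that satisfies (E1) and (a) but has a suffix violating (b). Playing a winning strategy of Prover against this rule, for all choices of children, then produces the required $t$ and $\lambda$.

\smallskip
\emph{The rule.} Along a branch $v_0,v_1,\dots$ with steps $c_0,c_1,\dots$, consider the graph with vertices $(k,q)$ for $q\in\lambda(v_k)$, and with an edge from $(k,q)$ to $(k+1,q')$ if a trace may move from $q$ to $q'$ on $c_k$. Order the vertices by their level $k$ and then by a fixed order on $Q$. For a vertex $x$ of level at most $\ell$, let $Z_x(\ell)$ be the set of states reachable from $x$ at level $\ell$. By (E1) every vertex has a successor, so this set is nonempty.

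At level $\ell$, Refuter forms a list $x_1,x_2,\dots$ greedily. A vertex $y$ of level at most $\ell$ is \emph{eligible} for place $j$ if, for each $i<j$, the set $Z_y(\ell)$ is disjoint from $Z_{x_i}(\ell)$ or is a proper subset of it. The vertex $x_j$ is the first eligible one, and the list ends if there is none. The sets $Z_{x_j}(\ell)$ are distinct, nonempty, and pairwise nested or disjoint, so there are at most $2|Q|$ of them. Whenever $x_j$ changes or becomes defined, Refuter restarts token $j$ with $Z_{x_j}(\ell)$.

Call $(k,q)$ \emph{dead} if $q\notin\pi(c_kc_{k+1}\cdots)$. Descendants of dead vertices are dead. By (a), traces satisfying the parity condition stay in the graph, so a vertex is dead if all its descendants at some level are. Suppose that (b) fails, so that there is a dead vertex $y$.

Let $r\ge0$ be greatest such that $x_1,\dots,x_r$ are eventually defined and constant, and use these names for their final values. For two fixed vertices, each of the properties that their sets meet, that one is included in the other, and that they are equal stays true once it holds. So every vertex is eventually always eligible or eventually always ineligible for place $r+1$. If there were vertices of the first kind, then $x_{r+1}$ would settle on the first of them. Hence all vertices are of the second kind.

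For $i=1,\dots,r$ in turn, replace $y$ by a common descendant of $y$ and $x_i$ if there is one. The final $y$ is dead, and for each $i$ its set is eventually always disjoint from, or always included in, that of $x_i$. As $y$ is eventually ineligible, its set eventually equals that of some $x_i$. Then $x_i$ is dead, and token $i$ rejects after its last restart.
\end{proof}

\begin{thm}\label{thm:exptime}
It is \EXP-complete to decide whether $L(\A)$ is unambiguous, and hardness holds for infinite binary trees. If $L(\A)$ is unambiguous, an unambiguous automaton for it can be computed.
\end{thm}
\begin{proof}
Compute $H$ and $\preceq$, and check (U1) for $P=\{h\in H\mid h\cap Q_0\ne\emptyset\}$ by inspection. For (U2), define sets of states along a tree $t$ by $R_\eps=Q_0$ and
\[
 R_{vi}=\{q_i\mid (q,t(v),q_1,\dots,q_n)\in\Delta,\ q\in R_v,\ q_j\in\tp(t|_{vj})\text{ for }j\neq i\}.
\]
Then $t[v\mapsto h]\in L(\A)$ iff $h\cap R_v\neq\emptyset$. Represent a counterexample to (U2) as a tree annotated with its types, the sets $R_v$, the antichain $W$ and the map $g$. An alternating automaton with polynomially many states verifies the annotation and the hypotheses of (U2). It checks $t[g]\notin L(\A)$ by running the dual of $\A$, treating each $w\in W$ as a leaf accepted by exactly the states in $g(w)$. So (U2) takes one more emptiness test. By Theorem~\ref{thm:char}, the problem is in \EXP. Given $\preceq$, the automaton in the proof of that theorem is constructed effectively.

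Universality of nondeterministic automata on finite trees is \EXP-hard~\cite{Sei90}. By the usual encoding of finite trees, the same holds for parity automata on infinite binary trees. Given such an automaton with language $K$, over an alphabet containing $a$ and $b$, construct in polynomial time an automaton for
\[ L=\{t\mid t|_1\in K\text{ or }t|_2\text{ contains an }a\}. \]
If $K$ contains all trees, so does $L$, and $L$ is unambiguous. Otherwise take $s\notin K$, and suppose that $L$ has an unambiguous automaton. As new initial states, take those $q_2$ for which there is a transition $(q,b,q_1,q_2)$ with $q$ initial and $q_1$ accepting $s$. This gives an unambiguous automaton for the trees containing an $a$, contradicting Example~\ref{exa:ambiguous}.
\end{proof}

\section{Conclusions and Future Work}\label{sec:fw}

Unambiguity of a regular tree language can be read off the imitation relation on the types of any automaton for it. The higher degrees of ambiguity remain open. Condition (U1) is necessary for finite ambiguity, but we do not know whether it is decidable that a language has an automaton with at most $k$ accepting runs per tree, for a given $k\ge2$, or with finitely many. We have also not tried to optimize the size of the unambiguous automaton.

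We have counted runs as maps on the nodes of a tree. For functors with nontrivial symmetries, one could instead count them up to automorphisms of the tree. The two conventions agree for polynomial functors, and it would be interesting to adapt Theorem~\ref{thm:char} to the second one.

Finally, the proof of Theorem~\ref{thm:recursion} uses the tree property in Lemma~\ref{lem:pieces}, where pieces at different nodes are chosen independently. It is natural to ask how much sharing a coalgebra can have while still admitting this form of recursion.

\end{document}
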